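\documentclass[11pt]{amsproc}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{A criterion for the flowability of Brouwer homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{37E30, 03E15}
\keywords{Brouwer homeomorphisms, flows, centralizers, analytic sets.}

\begin{abstract}
We prove that an orientation preserving fixed point free homeomorphism $h$ of the plane embeds in a flow if and only if it is isotopic to the identity in its own centralizer, and that it suffices for a power of $h$ to have this property. We also prove that the set of such $h$ is complete analytic, so that no Borel criterion exists.
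\end{abstract}

\maketitle

\section{Introduction}

A {\em Brouwer homeomorphism} is a homeomorphism of $\R^2$ which preserves the orientation and fixes no point. It is {\em flowable} if it is the time one map of a topological flow, which we then call a {\em flow of} the homeomorphism. To recognize the flowable ones is an old problem (\cite{A}, \cite{J}, \cite{U}).

Those conjugate to a translation were characterized by Ker\'ekj\'art\'o \cite{K}. The problem is already delicate for the next simplest class, the homeomorphisms preserving each leaf of a Reeb foliation. B\'eguin and Le Roux \cite{BL} showed that these need not be flowable. Le Roux, O'Farrell, Roginskaya and Short \cite{LORS} determined when they embed in a flow along the given foliation. They noted that their method extends to certain foliations with finitely many nonseparated leaves, and that the problem is harder when such leaves accumulate. Matsumoto \cite{M} let the foliation vary, and found how the flows of one such homeomorphism are constrained on the two nonseparated leaves. To our knowledge, no criterion was known for a general Brouwer homeomorphism.

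Denote by $Z(h)$ the group of homeomorphisms of $\R^2$ commuting with $h$, with the compact-open topology. Our criterion is as follows.

\begin{Theorem}\label{main}
For any Brouwer homeomorphism $h$, the following are equivalent.

(1) $h$ is flowable.

(2) $h$ is joined to the identity by a path in $Z(h)$.

(3) For some $q\geq1$, $h^q$ is joined to the identity by a path in $Z(h^q)$.

In particular every Brouwer homeomorphism with a flowable nonzero power is flowable.
\end{Theorem}

The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are obvious. In (2) the members of the path need not commute with one another, the trajectories may cross, and no invariant foliation is given. Both the foliation and the time along its leaves have to be constructed.

Condition (2) still asks for the existence of something. The second result shows that this is unavoidable.

\begin{Theorem}\label{complete}
In the Polish space of Brouwer homeomorphisms, the flowable ones form a complete analytic set.
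\end{Theorem}

Thus flowability is not a Borel condition, nor can it be obtained from one by universal quantification over points, sequences or compact sets.

Sect.\ 2 collects the tools. In Sect.\ 3 we show that under (3) the orbits of the identity path component of $Z(h^q)$ are lines or open sets, and we use a random walk to put a flow on the union of the lines. In Sect.\ 4 we show that on mutually nonseparated lines the trajectories of this flow can be followed simultaneously by a path in the centralizer. This allows us to extend the flow over the open orbits in Sect.\ 5. Theorem \ref{complete} is proved in Sect.\ 6, with the two examples of \cite{M} as building blocks. In Sect.\ 7 we show that neither an embedding in an action of $\Q$ nor flowability on an exhausting sequence of invariant discs implies flowability.

\section{Preliminaries}

Let $h$ be a Brouwer homeomorphism. An open disc $D$ is {\em free} if $h(D)\cap D=\emptyset$. Brouwer's lemma (see \cite{G}) says that the iterates of a free disc are pairwise disjoint. Hence all orbits tend to infinity, the nonzero powers of $h$ are Brouwer homeomorphisms, and the projection onto
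$$A=\R^2/\langle h\rangle$$
is a covering map. As in \cite{M} we shall work with this orientable surface, which in general is not Hausdorff. The preimage of $X\subset A$ is denoted by $\wt X$.

A point $x\in\R^2$ is {\em singular} if there are $x_k\to x$ and $\abs{n_k}\to\infty$ such that $h^{n_k}(x_k)$ converges. The image in $A$ of a nonsingular point is separated by open sets from every other point. A {\em line} is a closed subset of $\R^2$ homeomorphic to $\R$. An $h$-invariant line is always ordered so that $x<h(x)$.

\begin{lemma}\label{basic}
(1) The set of singular points is meager, and is invariant by $Z(h^q)$ for any $q\geq1$.

(2) The image $c\subset A$ of an $h$-invariant line is the core of an open annulus $W\subset A$.
\end{lemma}

\begin{proof}
(1) In the definition we may take $n_k$ constant mod $q$. So $h$ and $h^q$ have the same singular points, which gives the invariance. Cover the plane by countably many free discs. If $\lim h^{n_k}(x_k)$ lies in the disc $D$, then by Brouwer's lemma $x$ lies in the frontier of the open set $\bigcup_nh^n(D)$.

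(2) Two distinct points of $c$ have lifts $x<y<h(x)$. The arc $[x,y]$ lies in a free disc, so the two points are separated in $A$. The nonseparated pairs of distinct points form a closed subset of $A\times A$, since $A$ is locally Hausdorff. This set misses the compact set $c\times c$, so $c$ has a Hausdorff open neighbourhood. There $c$ is a two-sided simple closed curve.
\end{proof}

In (2), $\wt W$ is a strip $\R\times(-1,1)$ on which $h$ is the unit translation.

\medskip
Next we consider groups acting on $\R$. Call a topological group {\em admissible} if it is Polish, connected and locally connected. By the Mazurkiewicz--Moore--Menger theorem it is then path connected and locally path connected. We need the following case of Michael's selection theorem \cite[Theorem 1.2]{Mi}. Let $p$ be a continuous open map of a complete metric space onto an interval, with path connected fibres. Suppose that every neighbourhood $U$ of a point contains a neighbourhood $V$ such that any two points of $V$ in the same fibre are joined in $U$ by a path of that fibre. Then $p$ has a continuous section.

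For groups acting on one circle, sections like those below were constructed by Giblin and Markovic \cite{GM}.

\begin{lemma}\label{stab}
Let an admissible group $\Gamma$ act continuously on $\R$, and suppose $x$ is not fixed. Then the orbit $I$ of $x$ is an open interval, the stabilizer $\Gamma_x$ is admissible, and there is a continuous map $\sigma:I\to\Gamma$ with $\sigma(u)x=u$ and $\sigma(x)=1$.
\end{lemma}

\begin{proof}
The orbit is connected and homogeneous, hence an open interval. Given $a<x<b$ in $I$, there is a path $k_s$ $(-1\leq s\leq1)$ in $\Gamma$ such that $k_0=1$, $k_{-1}x=a$, $k_1x=b$, and $k_sx-x$ has the sign of $s$. Indeed, take a path $g_t$ from $1$ with $g_1x=b$, let $t_0$ be the last time when $g_tx=x$, and use $g_tg_{t_0}^{-1}$ $(t\geq t_0)$; likewise for $a$. In particular the orbit map $\Gamma\to I$ is open.

Suppose $g\in\Gamma_x$ is joined to $1$ by a path $g_t$ with $k_{-r}x<g_tx<k_rx$. The compact set
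$$\{(s,t)\in[-r,r]\times[0,1]\mid k_sx=g_tx\}$$
separates the vertical sides of the rectangle. So it contains a continuum joining the horizontal sides, which it can meet only at $s=0$. The image of this continuum by $(s,t)\mapsto k_s^{-1}g_t$ joins $1$ to $g$ in $\Gamma_x$. Since $a$ and $b$ are arbitrary, $\Gamma_x$ is connected. If $g$ is near $1$, we can take $r$ and the path $g_t$ small, with $k_s$ fixed, and the continuum is small. So $\Gamma_x$ is locally connected. Now Michael's theorem applies to the orbit map, whose fibres are the cosets of $\Gamma_x$. Finally replace the section $\sigma(u)$ by $\sigma(u)\sigma(x)^{-1}$.
\end{proof}

Suppose $\Gamma$ acts continuously on each of $m$ copies of $\R$, and diagonally on their product. For $x=(x_1,\dots,x_m)$, let $\Gamma_j$ be the stabilizer of $(x_1,\dots,x_j)$, with $\Gamma_0=\Gamma$, and let $J=\{j\mid\Gamma_j\neq\Gamma_{j-1}\}$.

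\begin{lemma}\label{cell}
If $\Gamma$ is admissible, then $\Gamma_x$ is path connected and the orbit map $\Gamma\to\Gamma x$ has a continuous section $\sigma$ with $\sigma(x)=1$. The orbit $\Gamma x$ is homeomorphic to $\R^J$, and projects homeomorphically onto an open subset of $\R^J$.
\end{lemma}

\begin{proof}
By Lemma \ref{stab}, each $\Gamma_j$ is admissible. Write $J=\{j_1<\dots<j_r\}$, and let $\sigma_i:I_i\to\Gamma_{j_i-1}$ be the section for the point $x_{j_i}$. Every coset of $\Gamma_x$ has a unique representative
$$g(u)=\sigma_1(u_1)\cdots\sigma_r(u_r),\qquad u\in I_1\times\dots\times I_r.$$
The $j_i$-th coordinate of $g(u)x$ is $\sigma_1(u_1)\cdots\sigma_{i-1}(u_{i-1})u_i$. Hence the map taking $u$ to the projection of $g(u)x$ in $\R^J$ is injective, and is an open embedding by invariance of domain. All the assertions follow.
\end{proof}

We call $\abs J$ the {\em rank} of $x$. Being the dimension of the orbit, it does not depend on the order of the coordinates. It cannot increase when coordinates are deleted, and a tuple of rank at least $r$ has $r$ coordinates forming a tuple of rank $r$.

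\medskip
Finally we recall the results of \cite{M}, which are needed only in Sects.\ 6 and 7. Given $\beta>0$ and a sequence $y_0>y_1>y_1'>y_2>y_2'>\cdots$ tending to $0$, take a continuous function $f$ on $(0,\infty)$ with
$$f(y_n)=n\beta,\qquad f(y_n')=n\beta-1,\qquad f=0\ \mbox{ on }[y_0,\infty),$$
affine between consecutive terms of the sequence. Glue two copies of $\R\times[0,\infty)$, with coordinates $(x_0,y)$ and $(x_1,y)$, along $y>0$ by $x_0=x_1+f(y)$. The result is a closed band $B_\beta$ (cf.\ \cite{L}). Its boundary lines are parametrized in opposite directions by $x_0$ and $x_1$, and the unit translations of the two charts define a homeomorphism $h_\beta$.

\begin{theorem}[{\cite[Proposition 3.1 and Sect.\ 4]{M}}]\label{mats}
(1) Any flow of $h_1$ induces the same flow of $\R$ on the two boundary lines.

(2) If $\beta$ is irrational, any flow of $h_\beta$ induces the flow $x\mapsto x+t$ on both boundary lines.
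\end{theorem}

\section{The flow on the leaves}

Until the end of Sect.\ 5, $h$ satisfies condition (3) of Theorem \ref{main}. Put $H=h^q$, and let $\varphi_t$ $(0\leq t\leq1)$ be a path in $Z(H)$ from the identity to $H$.

The paths in $Z(H)$ starting at the identity form a Polish group in the compact-open topology. Shrinking a path to its starting point shows that this group is admissible. Let $G$ be its quotient by the closed normal subgroup of loops. Thus $G$ is the identity path component of $Z(H)$, with a possibly finer topology for which it is admissible. It acts continuously on $\R^2$, and every path in $Z(H)$ starting at the identity is a path in $G$. Notice that $H\in G$ and that $h$ normalizes $G$.

\begin{proposition}\label{orbits}
Every orbit $O$ of $G$ is $h$-invariant. It is either a line, or an open set without singular points whose image in $A$ is an open annulus.
\end{proposition}

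\begin{proof}
Suppose first that $O$ is not open, so that it has empty interior. We claim that $O$ contains no triod, i.e.\ no union $Y$ of three arcs disjoint but for a common end point $z$.

Let $g_t$ be a path in $G$ from the identity, and let $\alpha$ be the union of two legs of $Y$. Take $t$ so small that the trajectories of the end points of $\alpha$ miss $z$ up to time $t$. The map $(w,s)\mapsto g_sw$ sends the square $\alpha\times[0,t]$ into $O$. If $z\notin g_t\alpha$, its boundary loop passes near $z$ only along $\alpha$. Straightening $\alpha$ by the Schoenflies theorem, we see that the winding numbers of the loop on the two sides of $\alpha$ near $z$ are different. Then the image of the square has an interior point, which is impossible. So for small $t$ the point $z$ lies on all three arcs $g_t\alpha$, which means $g_tz=z$. Applying this to the triods $\varphi_sY$ and the paths $\varphi_{s\pm t}\varphi_s^{-1}$, we find that $\varphi_sz$ is locally constant in $s$. Thus $Hz=z$, a contradiction.

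As $O$ is arcwise connected and unbounded, it contains no simple closed curve either. Therefore every nondegenerate locally connected continuum in $O$ is an arc (\cite[8.40]{N}). Let $\alpha\subset O$ be the unique arc from a point $x$ to $Hx$. The union $\alpha\cup H\alpha$ is an arc, and neither of $\alpha$, $H\alpha$ contains the other since $H$ has no fixed point. So they meet only at $Hx$. Any finite union of consecutive arcs $H^n\alpha$ is an arc, so $\ell=\bigcup_nH^n\alpha$ is an injective image of $\R$. It is a line, since $H^n\alpha\subset\{\varphi_tH^nx\mid 0\leq t\leq1\}$ tends to infinity. An arc of $O$ arriving at $\ell$ from outside would produce a triod. Hence $O=\ell$.

In general $h$ permutes the orbits and $H$ preserves them. Let $p$ be the least period of $O$ under $h$. If $O$ is open, it has no singular point by Lemma \ref{basic} (1), and it is simply connected since all the other orbits are connected and unbounded. So $O/\langle h^p\rangle$ is an open annulus. The preimage of its core is closed in $\R^2$, again because $O$ has no singular point. In either case, $O$ contains an $h^p$-invariant line $\ell$.

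Assume $p\geq2$. The disjoint lines $\ell,h\ell,\dots,h^{p-1}\ell$ are the edges of a finite tree whose vertices are the complementary regions. The map $h$ permutes the edges transitively, so it fixes a vertex, which is adjacent to all of them. The closure of this region is a closed disc minus $p$ boundary points. The extension of $h$ to the disc preserves the orientation and none of the boundary arcs, so it has no fixed point on the boundary. Then it has one inside, a contradiction.
\end{proof}

The orbits which are lines, and also their images in $A$, will be called {\em leaves}. Let $K\subset A$ be the union of the leaves. It is closed, and $\wt K$ contains the singular points. The annuli which are the components of $A-K$ are called {\em gaps}. The leaf through $x\in\wt K$ is
\begin{equation}\label{leaf}
\{H^n\varphi_tx\mid n\in\Z,\ 0\leq t\leq1\}.
\end{equation}
Hence any leaf passing close enough to a leaf $c\subset A$ lies in a prescribed neighbourhood of $c$.

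Let $\nu$ be the law of $h^i\varphi_t^{\pm1}h^{-i}\in G$, where $i\in\{0,\dots,q-1\}$, $t\in[0,1]$ and the sign are independent and uniformly distributed. It is symmetric and invariant under conjugation by $h$, and its support is compact and contains all the $\varphi_t$. A probability measure $\mu$ is {\em stationary} if $\mu=\int g_*\mu\,d\nu(g)$. The next lemma is a case of known results (\cite{DKN}, \cite{Mal}), and the use of such measures as coordinates comes from \cite{DKN} and \cite{DKNP}. We include a proof.

\begin{lemma}\label{measure}
For any leaf $\ell$, the circle $\ell/\langle H\rangle$ carries a unique stationary measure $\mu$. It has full support and no atoms.
\end{lemma}

\begin{proof}
A stationary measure $\mu$ exists by the Markov--Kakutani theorem. Its support, and the finite set of its atoms of maximal mass, are invariant by the support of $\nu$. By (\ref{leaf}) the former is the whole circle and the latter is empty.

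Use $\mu$ as arc length. By symmetry, $\int\mu(gI)\,d\nu(g)=\mu(I)$ for any arc $I$. So the operator $Mu(x)=\int u(gx)\,d\nu(g)$ does not increase Lipschitz constants. For Lipschitz $u$, a subsequence of the Ces\`aro means of $M^nu$ converges uniformly to a function fixed by $M$. The set where this function is maximal is invariant by the support of $\nu$, so the function is a constant. This constant is the integral of $u$ for every stationary measure.
\end{proof}

By uniqueness $\mu$ is $h$-invariant. Lift it to $\ell$ and normalize it so that $[x,h(x)]$ has mass one. This gives a coordinate $\ell\cong\R$, unique up to translation, which we use from now on. For $x\in\wt K$ put
$$\Psi^t(x)=x+t.$$
Of course $\Psi^1=h$.

\begin{proposition}\label{cont}
$\{\Psi^t\}$ is a continuous flow on $\wt K$.
\end{proposition}

\begin{proof}
Let $x_k\to x$ in $\wt K$ and $t_k\to t$ in $[0,1]$. Denote the leaves of $x_k$ and $x$ by $\ell_k$ and $\ell$. Take a strip $\wt W=\R\times(-1,1)$ about $\ell=\R\times\{0\}$ as in Lemma \ref{basic}, whose first coordinate $s$ extends the coordinate of $\ell$. By (\ref{leaf}), $\ell_k$ lies in arbitrarily thin substrips for large $k$. Any weak limit in $\wt W/\langle H\rangle$ of the stationary measures of the $\ell_k$ is a stationary measure on $\ell/\langle H\rangle$. So by uniqueness the measure of $\ell_k\cap\{a\leq s\leq b\}$ tends to $b-a$, uniformly for bounded $a\leq b$.

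We claim that for any $\delta>0$ and all large $k$,
\begin{equation}\label{back}
a<b\mbox{ in }\ell_k\ \Longrightarrow\ s(b)>s(a)-\delta.
\end{equation}
Otherwise, along a subsequence, there are $a_k<b_k$ in $\ell_k$ with $s(b_k)=s(a_k)-\delta$. Applying powers of $H$, we may assume that they converge to points $a>b$ of $\ell$. Let $w_k$ minimize $s$ on a positive half of $\ell_k$. By (\ref{leaf}) some $H^{n_k}\varphi_{r_k}$ sends $a_k$ to $w_k$. It sends $b_k$ beyond $w_k$, so $s(\varphi_{r_k}b_k)\geq s(\varphi_{r_k}a_k)$. In the limit we get $\varphi_rb\geq\varphi_ra$ for some $r$. This is absurd, since $\varphi_r$ is increasing on $\ell$.

Put $y_k=\Psi^{t_k}(x_k)\in[x_k,h(x_k)]$. By (\ref{back}) the sequence $s(y_k)$ is bounded, and
$$\ell_k\cap\{s(x_k)+\delta\leq s\leq s(y_k)-\delta\}\subset[x_k,y_k]\subset\{s(x_k)-\delta\leq s\leq s(y_k)+\delta\}.$$
Comparing measures gives $s(y_k)\to s(x)+t$, that is, $y_k\to\Psi^t(x)$.
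\end{proof}

\section{Nonseparated leaves}

A sequence of $A$ may converge to points of many leaves at once, and a flow extending $\{\Psi^t\}$ must then follow all of them. The purpose of this section is to show that there are paths which do so.

\begin{proposition}\label{follow}
Let $z_k\in\R^2$ and $x_1,\dots,x_m\in\wt K$. Suppose that for each $i$ there are integers $n(k,i)$ with $H^{n(k,i)}z_k\to x_i$. Then there is a path $g_t$ $(0\leq t\leq q)$ in $G$ from the identity to $H$ such that
$$g_tx_i=\Psi^t(x_i)\qquad\mbox{for all }t\mbox{ and }i.$$
\end{proposition}

We prepare two lemmas on the action of $G$ on products of leaves, with ranks as in Sect.\ 2. Call a leaf {\em rigid} if $G$ acts on it by translations. For points on a single leaf, Lemma \ref{pair} and the first step of Lemma \ref{triple} correspond to results of \cite{GM}.

\begin{lemma}\label{pair}
(1) If $(x,y)\in\ell\times\ell'$ has rank one, its orbit is the graph of a $G$-equivariant translation $\ell\to\ell'$.

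(2) If $\ell$ is not rigid, there is $\tau>0$ such that translation by $\tau$ commutes with $G$ and, for each $u\in\ell$, the fixed set of $G_u$ in $\ell$ is $u+\tau\Z$. The complementary intervals are orbits of $G_u$.

(3) If $(x,y)$ has rank two and its orbit is not $\ell\times\ell'$, then $\ell$ is not rigid, and an equivariant translation identifies $\ell'$ with $\ell$ so that the orbit is $\{(u,v)\mid u<v<u+\tau\}$.
\end{lemma}

\begin{proof}
(1) By Lemma \ref{cell}, the orbit projects homeomorphically onto both factors. So it is the graph of an equivariant homeomorphism, which is increasing as it commutes with $H$. It preserves the stationary measures by their uniqueness.

(2) By (1) the fixed set of $G_u$ is $u+\Lambda$, where $\Lambda$ is the closed group of translations commuting with $G$. It contains $q$, and it is not $\R$ since $\ell$ is not rigid. The other orbits of $G_u$ are open intervals by Lemma \ref{stab}.

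(3) The group $G_x$ is not transitive on $\ell'$, so it has a fixed point there. Apply (1), and then (2).
\end{proof}

\begin{lemma}\label{triple}
Suppose that $x=(x_1,x_2,x_3)\in\ell_1\times\ell_2\times\ell_3$ has rank two, and so has each pair of its coordinates. Then its orbit $\Sigma$ contains $x+(t,t,t)$ for all $t$.
\end{lemma}

\begin{proof}
By Lemma \ref{cell}, any two coordinates of a point of $\Sigma$ determine the third one continuously.

We first show that $\Sigma$ projects onto one of the planes $\ell_i\times\ell_j$. If not, Lemma \ref{pair} allows us to identify the three leaves and, after renumbering, to assume $x_1<x_3<x_2<x_1+\tau$. Then $\Sigma$ is the graph of a function $P(u,v)$ on $\{u<v<u+\tau\}$, with $u<P(u,v)<v$. By Lemma \ref{pair} (2), $P(u,\cdot)$ is a homeomorphism of $(u,u+\tau)$ and $P(\cdot,v)$ is a homeomorphism of $(v-\tau,v)$. Both are increasing because $u<P<v$. Thus for $x_1<u<x_2$,
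$$P(u,x_1+\tau)>P(u,x_2)>P(x_1,x_2)=x_3.$$
But the left hand side tends to $x_1$ as $u\to x_1$, a contradiction. Applied to three points of one leaf which are distinct mod $\tau$, this argument also shows that
\begin{equation}\label{three}
\mbox{a leaf which is not rigid contains a triple of rank three.}
\end{equation}

We may now assume that $\Sigma$ is the graph of a function $P:\ell_1\times\ell_2\to\ell_3$, injective in each variable. We claim that $G_x$ fixes $\ell_1$ pointwise. Otherwise it has an orbit $(a,b)\subset\ell_1$, bounded since $x_1+q\Z$ is fixed. It fixes the point $x'=(a,x_2,P(a,x_2))\in\Sigma$. Choose $g_k\in G_x$ such that $g_ku\to a$ for some $u\in(a,b)$, and put
$$I_i=\{w\in\ell_i\mid g_kw\to x_i'\}.$$
Each $I_i$ is an interval containing $x_i'$, and $I_1$ is bounded and not a point. If two coordinates of a point of $\Sigma$ lie in the respective $I_i$, so does the third. It follows that $I_3$, and then $I_2$, is not a point. Moreover for every $v\in I_2$, the preimage of $I_3$ by the open embedding $P(\cdot,v)$ is $I_1$. So $P(\sup I_1,v)$ is an end point of $I_3$ for infinitely many $v$. This contradicts the injectivity in $v$.

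By the claim, any triple in $\ell_1$ has rank at most two, so $\ell_1$ is rigid by (\ref{three}). The same holds for $\ell_2$. Then $G$ acts on $\Sigma$, and hence on $\ell_3$, through an abelian group. So $G_{x_3}$ fixes $\ell_3$ pointwise, and $\ell_3$ is rigid too. Consequently $\Sigma-x$ is a subgroup of $\R^3$. Being the graph of a continuous function on $\R^2$, it is a linear subspace. It contains $(q,q,q)$ since $H\in G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{follow}]
We first show that $x=(x_1,\dots,x_m)$ has rank at most two. If not, we may assume that $(x_1,x_2,x_3)$ has rank three. Its orbit contains a round sphere $S\subset\R^3$, and has a section $\sigma$ by Lemma \ref{cell}. By the Borsuk--Ulam theorem there are antipodal points $w_k,w_k'\in S$ with
$$\sigma(w_k)z_k=\sigma(w_k')z_k\quad\mbox{in }\R^2.$$
Assume that they converge to $w$ and $w'$. Applying $H^{n(k,i)}$ and taking the limit, we get $\sigma(w)x_i=\sigma(w')x_i$ for $i=1,2,3$. That is, the antipodal points $w$ and $w'$ coincide, which is absurd.

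Next we show that $x(t)=(x_1+t,\dots,x_m+t)$ lies in the orbit of $x$. In rank one this follows from Lemma \ref{pair} (1). Otherwise assume that $(x_1,x_2)$ has rank two. By Lemma \ref{pair} (3) there is $g\in G$ with $gx_1=x_1+t$ and $gx_2=x_2+t$. For $j\geq3$ we then have $gx_j=x_j+t$. This follows from Lemma \ref{pair} (1) if $(x_1,x_j)$ or $(x_2,x_j)$ has rank one, and from Lemma \ref{triple} if not.

Now let $\sigma$ be a section over the orbit of $x$ with $\sigma(x)=1$. Since $G_x$ is path connected, it contains a path $d_t$ $(0\leq t\leq q)$ from $1$ to $\sigma(x(q))^{-1}H$. Put $g_t=\sigma(x(t))d_t$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We have to extend $\{\Psi^t\}$ over the gaps. Since points of $A-K$ are separated from all other points, a compact subset of $A$ meets $A-K$ in a relatively closed set, and a compact subset of $A-K$ is closed in $A$.

Let $c\subset A$ be a leaf. Call a side of $c$ {\em isolated} if it has a collar $c\times(0,1]$ disjoint from $K$. Such a collar is closed and essential in a gap, so the thinner collars form a basis of neighbourhoods of an end of that gap. We say that this end is {\em attached} to $c$. An end may be attached to many leaves. On a side which is not isolated, there are leaves converging to $c$ by (\ref{leaf}), and they bound thin annuli with $c$. So the gaps passing close enough to $c$ on that side lie in any prescribed neighbourhood of $c$.

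It follows that a sequence in a single gap can converge to a point of $K$ only from an isolated side. In particular, both ends of a gap contained in a compact subset of $A$ are attached. It also follows that each leaf has arbitrarily small compact annular neighbourhoods $E$, bounded by leaves or by curves in gaps, such that $E\cap K$ is a union of leaves.

Choose countably many such annuli $E_j$ $(j\geq1)$, each contained in an open annulus $W_j$ as in Lemma \ref{basic}, so that every leaf lies in some $\Int E_j$. For each attached end we select one leaf to which it is attached, and include in the family a sequence of pairs $E_j\subset W_j$ about this leaf such that the $W_j$ shrink to it.

There is a continuous function $\pi_j:\wt W_j\to\R$ such that
\begin{equation}\label{pi}
\pi_j\circ h=\pi_j+1,\qquad \pi_j\circ\Psi^t=\pi_j+t\ \mbox{ on }\wt E_j\cap\wt K.
\end{equation}
Indeed, if $s$ is the first coordinate of the strip, put $\pi_j(x)=\int_0^1(s(\Psi^tx)-t)\,dt$ on $\wt E_j\cap\wt K$, and extend $\pi_j-s$ from $E_j\cap K$ to $W_j$ by Tietze's theorem.

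A {\em track} is a continuous map $\gamma:\R\to\R^2-\wt K$ with $\gamma(t+q)=H\gamma(t)$. We say that a track meets, contains or lies in a subset of $A$ if its projection does. It is {\em $n$-good} if for each $j\leq n$ such that it meets $E_j$, it lies in $W_j$ and
$$\osc_{t\in\R}\,(\pi_j(\gamma(t))-t)<1/n,$$
where $\osc$ is the supremum minus the infimum. This condition is open for uniform convergence on $[0,q]$, and it becomes stronger as $n$ grows.

\begin{lemma}\label{good}
For each $n\geq1$ there is an open neighbourhood $V_n$ of $K$ such that every point of $V_n-K$ lies on an $n$-good track.
\end{lemma}

\begin{proof}
Otherwise there are points $z_k\notin\wt K$, lying on no $n$-good track, which converge to a point $x\in\wt K$. Any limit of a sequence $H^{n_k}z_k$ is singular or an iterate of $x$, and so lies in $\wt K$. After passing to a subsequence, each $j\leq n$ is of one of two types. Either some sequence $H^{n(k,j)}z_k$ converges to a point $x_j\in\wt E_j$, or this happens along no subsequence.

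Apply Proposition \ref{follow} to $x$ and the points $x_j$, and let $\gamma_k$ be the track with $\gamma_k(t)=g_tz_k$ for $0\leq t\leq q$. If $j$ is of the first type, then $H^{n(k,j)}\gamma_k(t)\to\Psi^t(x_j)$ uniformly on $[0,q]$. By (\ref{pi}) the condition for $j$ holds for large $k$.

If $j$ is of the second type, then $\gamma_k$ misses $E_j$ for large $k$. If not, we would have $H^{n_k}g_{t_k}z_k\to y\in\wt E_j$ and $t_k\to t$ along a subsequence. Then $H^{n_k}z_k\to g_t^{-1}y$. This point is in $\wt K$ and on the same leaf as $y$, hence in $\wt E_j$, contrary to the type of $j$. So $\gamma_k$ is $n$-good for large $k$, a contradiction.
\end{proof}

Identify each gap with the flat cylinder $S^1\times\R$.

\begin{lemma}\label{simple}
If $z\in A-K$ lies on an $n$-good track, there are an open neighbourhood $D$ of $z$ and an essential simple closed polygon $C$ with the following properties.

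(1) Every point of $D$ lies on an $n$-good track containing $C$.

(2) If $j\leq n$ and $C\subset E_j$, then $\pi_j(w')>\pi_j(w)-2/n$ for any $w\leq w'$ in $\wt C$.
\end{lemma}

\begin{proof}
We may assume that the track $\gamma$ through $z$ projects to a polygonal loop with finitely many self-intersections. Choose $a<b$ such that $\gamma(b)=h^d\gamma(a)$ with $d\neq0$, and with $b-a$ minimal. All proper subloops of the projection of $\gamma\vert_{[a,b]}$ are contractible. Erasing them in order leaves a simple closed polygon $C$ of degree $d$, so $d=\pm1$.

In the situation of (2), $\abs{d-(b-a)}<1/n$, whence $d=1$. So $\wt C$ consists of the iterates of an arc which runs through points $\gamma(t)$, $a\leq t\leq b$, in increasing order of $t$. Along each of these arcs $\pi_j$ drops by less than $1/n$, and it gains $1$ from one end to the other. This gives (2). To get (1), insert in $\gamma$ a quick excursion from $z$ to a nearby point and back.
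\end{proof}

We now cut the gaps into compact annuli. Arrange that the $V_n$ decrease and have intersection $K$. For $z\in A-K$, let $\lambda(z)$ be the largest $n$ with $z\in V_n$, or $0$ if there is none. If an end of a gap is not attached, redefine $\lambda$ to be $0$ on the corresponding half of the cylinder. If $\lambda(z)\geq1$, let $D_z$ and $C_z$ be given by Lemma \ref{simple} with $n=\lambda(z)$. If $\lambda(z)=0$, let $C_z$ be the horizontal circle through $z$, and $D_z$ any open neighbourhood of $z$. We take all the $D_z$ of diameter less than one.

When $z$ tends to an end of a gap $U$, so does $C_z$. This is clear if the end is not attached. If it is, let $c$ be the leaf selected for it. Then $\lambda(z)\to\infty$. So for each of the $W_j$ shrinking to $c$, the track containing $z$ and $C_z$ eventually lies in $W_j$, on the same side of $c$ as $z$.

Choose a closed discrete set $X\subset U$ such that the $D_z$ $(z\in X)$ cover $U$. The family $\{C_z\}_{z\in X}$ is locally finite. Take a maximal subfamily of pairwise disjoint curves. It goes out to both ends, so it cuts $U$ into compact annuli, which we call {\em cells}. For a cell $Q$ put
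$$n(Q)=\min\{\lambda(z)\mid z\in X,\ (D_z\cup C_z)\cap Q\neq\emptyset\}.$$
The cells have the following properties.

\smallskip
(a) $n(Q)\to\infty$ as $Q$ tends to an attached end.

(b) If $U\subset V_n$ and both ends of $U$ are attached, then $n(Q)\geq n$ for all its cells.

(c) If $n(Q)\geq1$, every point of $Q$ lies on an $n(Q)$-good track which meets $\partial Q$.

\smallskip\noindent
The first two are clear. For (c), the point lies on such a track containing some $C_z$ with $z\in X$. By maximality $C_z$ meets a curve of the subfamily, so the track is not contained in $\Int Q$.

For each curve $C=C_z$ of the subfamily, choose a homeomorphism $\theta_C:\wt C\to\R$ with $\theta_C\circ h=\theta_C+1$ and
\begin{equation}\label{theta}
\osc_{\wt C}\,(\theta_C-\pi_j)\leq6/\lambda(z)\quad\mbox{whenever }j\leq\lambda(z)\mbox{ and }C\subset E_j.
\end{equation}
To do so, fix one such $j$, if there is any. By Lemma \ref{simple} (2), a strictly increasing perturbation of $w\mapsto\max_{w'\leq w}\pi_j(w')$ is within $2/\lambda(z)$ of $\pi_j$. For any other such index $i$, the oscillation of $\pi_i-\pi_j$ is less than $2/\lambda(z)$, since $C$ lies on a $\lambda(z)$-good track. Translation in the coordinate $\theta_C$ is a flow of $h$ on $\wt C$.

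Below, $O(\cdot)$ involves only absolute constants.

\begin{lemma}\label{fill}
For each cell $Q$, the flow on $\partial\wt Q$ extends to a flow $\{\Phi^t\}$ of $h$ on $\wt Q$ with the following property. If $n=n(Q)\geq5$, $j\leq n$ and $Q\subset E_j$, then
$$\pi_j\circ\Phi^t=\pi_j+t+O(1/n)\quad\mbox{on }\wt Q.$$
\end{lemma}

\begin{proof}
Let $(\xi,\eta):\wt Q\to\R\times[0,1]$ be a homeomorphism conjugating $h$ to the unit translation. On the line $\eta=i$ $(i=0,1)$ write $\theta_C=\theta_i(\xi)$, adding a constant so that $\theta_i(0)=0$. Put
$$\theta=(1-\eta)\theta_0(\xi)+\eta\,\theta_1(\xi).$$
Then $(\theta,\eta)$ are coordinates on $\wt Q$, and translation in $\theta$ extends the given flow. It remains to choose $\xi$ well when $n\geq5$ and $J=\{j\leq n\mid Q\subset E_j\}$ is nonempty. Put $\varepsilon=1/n$.

For $i,j\in J$, the function $\pi_i-\pi_j$ descends to $W_i\cap W_j$. It oscillates by less than $2\varepsilon$ along any $n$-good track meeting $Q$, in particular on each boundary circle. By (c) its range on $Q$ is covered by two intervals of length $8\varepsilon$. As $Q$ is connected,
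\begin{equation}\label{diff}
\osc_Q(\pi_i-\pi_j)\leq16\varepsilon.
\end{equation}

Fix $j\in J$, and take a piecewise linear function $\pi$ on $\wt Q$ with $\pi\circ h=\pi+1$ and $\abs{\pi-\pi_j}<\varepsilon/2$. From any $w\in\wt Q$, follow the track given by (c) until it first meets $\partial\wt Q$, and continue along the boundary. We obtain a path in $\wt Q$ to the right (positive) end on which $\pi\geq\pi(w)-4\varepsilon$. Likewise there is a path to the left end on which $\pi\leq\pi(w)+4\varepsilon$.

Choose an integer $r$ with $5\varepsilon\leq1/r\leq10\varepsilon$, and numbers $a_k=a_0+k/r$ $(k\in\Z)$ which are not values of $\pi$ at vertices. The set $\pi^{-1}(a_k)$ is a compact $1$-manifold separating the ends of $\wt Q$. So it contains an arc $\alpha_k$ joining the two boundary lines, and we may take $\alpha_{k+r}=h(\alpha_k)$. The paths above show that $\pi\leq a_k+4\varepsilon$ to the left of $\alpha_k$, and $\pi\geq a_k-4\varepsilon$ to its right. Hence $\alpha_{k+1}$ lies to the right of $\alpha_k$, and $\pi=a_k+O(\varepsilon)$ on the rectangle between them.

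By the Schoenflies theorem we can choose $(\xi,\eta)$ so that it maps this rectangle onto $[a_k,a_{k+1}]\times[0,1]$ for each $k$. Then $\xi=\pi_j+O(\varepsilon)$. By (\ref{theta}) we get $\theta_i(\xi)=\xi+O(\varepsilon)$, and so $\theta=\pi_j+O(\varepsilon)$. This proves the estimate for $j$, and (\ref{diff}) gives it for the other indices in $J$.
\end{proof}

The flows of Lemma \ref{fill} fit together into a continuous flow on $\R^2-\wt K$. Setting $\Phi^t=\Psi^t$ on $\wt K$, we get an action of $\R$ on the plane with $\Phi^1=h$. By Proposition \ref{cont}, it only remains to show that
$$\Phi^{t_k}(z_k)\to\Psi^t(x)\qquad\mbox{if }z_k\notin\wt K,\ z_k\to x\in\wt K,\ t_k\to t.$$

Let $c\subset\Int E_j$ be the leaf containing the image of $x$, and let $Q_k$ be a cell containing the image of $z_k$. We may assume that the $z_k$ approach $\wt c$ from one side. Then the $Q_k$ eventually lie in any neighbourhood of $c$, and $n(Q_k)\to\infty$. If the side is isolated, this holds by (a), since the $Q_k$ tend to an end attached to $c$. If it is not, the whole gaps containing the $Q_k$ converge to $c$; being contained in $E_j$, they have both ends attached, and (b) applies.

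Lemma \ref{fill} now gives $\pi_j(\Phi^{t_k}(z_k))\to\pi_j(x)+t$. As $\pi_j$ is proper on $\wt E_j$, the points $\Phi^{t_k}(z_k)$ eventually stay in a compact subset of $\wt E_j$. Any limit point lies on $\wt c$, and equals $\Psi^t(x)$ by (\ref{pi}). Theorem \ref{main} is proved. \qed

\section{Proof of Theorem \ref{complete}}

The Brouwer homeomorphisms form a $G_\delta$ subset of the Polish group of homeomorphisms of the plane. The flows also form a Polish space, on which the time one map is continuous. So the flowable Brouwer homeomorphisms form an analytic set. The trees on $\N$ having an infinite branch form a complete analytic set (\cite[27.1]{Ke}). It therefore suffices to assign continuously to each tree $T$ a Brouwer homeomorphism $h_T$ which is flowable exactly when $T$ has an infinite branch.

Let $\FF$ be the set of flows of the unit translation of $\R$. Each has the form $\psi^t(x)=\kappa^{-1}(\kappa(x)+t)$, where $\kappa$ is a homeomorphism commuting with that translation. Convex combinations of the $\kappa$ give a path between any two elements of $\FF$.

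We use three kinds of pieces. Each is a simply connected surface with parametrized boundary lines, equipped with a homeomorphism which is the unit translation on each of them.

A {\em wire} is the band $(B_1,h_1)$ of Theorem \ref{mats}. As in \cite[Example 4.1]{M}, each $\psi\in\FF$ is induced on its boundary by a flow. Indeed, $(x_0,x_1)$ maps each region where $f$ is affine and nonconstant homeomorphically onto a strip $\{a\leq x_0-x_1\leq b\}$ with $a,b\in\Z$, and there we use $\psi^t\times\psi^t$. On the region $y\geq y_0$ we use $(x_0,y)\mapsto(\psi^t(x_0),y)$.

For $\psi\in\FF$, a {\em $\psi$-pin} is the band $(B_\beta,h_\beta)$ with $\beta$ irrational, whose boundary lines are reparametrized so that the translation flow reads $\psi$. It has a flow, and all its flows induce $\psi$ on both boundary lines.

To make a {\em relay}, start with the unit translation of $\R\times[0,1)$. For each $n\geq0$, identify $\R\times[2^{-n-1},2^{-n})$ with the chart $(x_0,y)$ of a wire by a change of the second coordinate, and add the other boundary line $\ell_n$ of that wire. The result is a simply connected Hausdorff surface. Its boundary consists of the {\em input} $\R\times\{0\}$ and the {\em outputs} $\ell_n$.

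\begin{lemma}\label{relay}
(1) If a flow of the relay induces $\psi$ on the input and $\psi_n$ on $\ell_n$, then $\psi_n^t(x)\to\psi^t(x)$ for all $t$ and $x$.

(2) If $\psi,\psi_n\in\FF$ and $\psi_n=\psi$ for all large $n$, there is such a flow.
\end{lemma}

\begin{proof}
(1) The singular set of the relay is the union of the boundary lines of its wires. So the flow preserves each of these lines, and each wire. By Theorem \ref{mats} (1) it induces $\psi_n$ on $\R\times\{2^{-n-1}\}$. Now use continuity along the input.

(2) On the $n$-th wire take the flow constructed above from $\psi_n$. For $n\geq1$ replace it on the region $y\geq y_0$ by $(x_0,y)\mapsto(\psi_{n,y}^t(x_0),y)$, where $\psi_{n,y}$ runs along the path from $\psi_n$ to $\psi_{n-1}$ and is constant for large $y$. These flows fit together. Near the input they preserve each wire and move the first coordinate by $\psi$, so they extend continuously to it.
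\end{proof}

Fix two distinct flows $\chi,\chi'\in\FF$. Identify a $\chi'$-pin with the band $B_1$ by a homeomorphism respecting the boundary parameters. This band now carries two homeomorphisms, that of the wire and that of the pin, which agree on the boundary.

For each finite sequence $s$ of natural numbers take a copy $B(s)$ of this band and a relay $R(s)$. Using the parameters, glue the second boundary line of $B(s)$ to the input of $R(s)$, and the $n$-th output of $R(s)$ to the first boundary line of $B(sn)$. To the first boundary line of $B(\emptyset)$ glue a $\chi$-pin, and to its other side a half plane with the unit translation. The pieces form a locally finite family, glued in the pattern of a tree. So their union is a noncompact simply connected Hausdorff surface without boundary, which we identify with $\R^2$.

Given a tree $T$, let
$$T^*=\{s\mid\mbox{some }u\in T\mbox{ of the same length has }u(i)\leq s(i)\mbox{ for all }i\}.$$
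Define $h_T$ by making $B(s)$ a wire if $s\in T^*$, and a $\chi'$-pin otherwise. It is a Brouwer homeomorphism. A compact set meets finitely many pieces, and whether $s\in T^*$ depends on a finite part of $T$. So $T\mapsto h_T$ is continuous.

Suppose that $T$ has an infinite branch $b$. Put $\psi_s=\chi$ if $s(i)\geq b(i)$ for all $i$ in the domain of $s$, and $\psi_s=\chi'$ otherwise. In the first case $B(s)$ is a wire. So in both cases $B(s)$ has a flow inducing $\psi_s$ on its boundary. For each $s$ we have $\psi_{sn}=\psi_s$ for all large $n$, so by Lemma \ref{relay} (2) these flows extend over the relays. Since $\psi_\emptyset=\chi$, they extend over the two remaining pieces. Thus $h_T$ is flowable.

Conversely suppose that $h_T$ has a flow. The boundary lines of the pieces are path components of the singular set, so the flow preserves them, and preserves each piece. By Theorem \ref{mats} it induces one and the same $\psi_s\in\FF$ on the two boundary lines of $B(s)$, and $\psi_\emptyset=\chi\neq\chi'$. Whenever $\psi_s\neq\chi'$, we have $s\in T^*$, and $\psi_{sn}\neq\chi'$ for some $n$ by Lemma \ref{relay} (1). So $T^*$ has an infinite branch. The elements of $T$ bounded termwise by this branch form an infinite finitely branching tree. By K\"onig's lemma $T$ has an infinite branch. \qed

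\section{Examples}

We end with two examples, built from the pieces of Sect.\ 6, which show that two other natural conditions do not imply flowability.

\begin{example}
There is a nonflowable Brouwer homeomorphism which is the time one map of an action of $\Q$ by homeomorphisms. In particular it has roots of all orders.
\end{example}

Blow up one orbit of the action of $\Q/\Z$ on the circle by rotations, in the manner of Denjoy. Lift the result to an action $\{\rho^r\}$ of $\Q$ on $\R$, with $\rho^1$ the unit translation. It has a nondense orbit, so it is not the restriction of an element of $\FF$. For each $n$ choose $\psi_n\in\FF$ with $\psi_n^{1/n!}=\rho^{1/n!}$. Glue a $\psi_n$-pin to the $n$-th output of a relay, and half planes to all the remaining boundary lines. We get a Brouwer homeomorphism $h$. A flow of $h$ would induce on the input a flow $\psi$ with $\psi^r=\lim\psi_n^r=\rho^r$ for all $r\in\Q$, by Lemma \ref{relay} (1). So $h$ is not flowable.

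On the other hand, the construction of Lemma \ref{relay} (2) gives a flow of $h$ on the complement of the closed half plane glued to the input. For $r\in\Q$ and all large $n$, every flow on the path from $\psi_n$ to $\psi_{n-1}$ has time $r$ map $\rho^r$, because the equation $\kappa\circ\rho^r=\kappa+r$ is preserved by convex combinations. So the time $r$ map extends over the half plane by $(x,y)\mapsto(\rho^r(x),y)$. This gives the action of $\Q$.

\begin{example}
There is a nonflowable Brouwer homeomorphism $h$ such that the plane is an increasing union of invariant open discs, on each of which $h$ is flowable.
\end{example}

Take $h=h_T$ for $T=\{\emptyset\}$, which is not flowable by Sect.\ 6. Let $U_m$ be obtained from the plane by deleting the outputs $\ell_n$ $(n\geq m)$ of $R(\emptyset)$ and everything beyond them. The $U_m$ are invariant open discs exhausting the plane. Prescribe $\chi$ on the boundary of $B(\emptyset)$ and on the deleted outputs, and $\chi'$ on the boundaries of all the other bands $B(s)$ in $U_m$. Lemma \ref{relay} (2) then gives a flow of $h$ on $U_m$.

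\begin{thebibliography}{DKNP}

\bibitem[A]{A} S. A. Andrea, {\em On homeomorphisms of the plane, and their embedding in flows}, Bull. Amer. Math. Soc. {\bf 71} (1965), 381--383.

\bibitem[BL]{BL} F. B\'eguin and F. Le Roux, {\em Ensemble oscillant d'un hom\'eomorphisme de Brouwer, hom\'eomorphismes de Reeb}, Bull. Soc. Math. France {\bf 131} (2003), 149--210.

\bibitem[DKN]{DKN} B. Deroin, V. Kleptsyn and A. Navas, {\em Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire}, Acta Math. {\bf 199} (2007), 199--262.

\bibitem[DKNP]{DKNP} B. Deroin, V. Kleptsyn, A. Navas and K. Parwani, {\em Symmetric random walks on ${\rm Homeo}^+(\R)$}, Ann. Probab. {\bf 41} (2013), 2066--2089.

\bibitem[GM]{GM} J. Giblin and V. Markovic, {\em Classification of continuously transitive circle groups}, Geom. Topol. {\bf 10} (2006), 1319--1346.

\bibitem[G]{G} L. Guillou, {\em Th\'eor\`eme de translation plane de Brouwer et g\'en\'eralisations du th\'eor\`eme de Poincar\'e--Birkhoff}, Topology {\bf 33} (1994), 331--351.

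\bibitem[J]{J} G. D. Jones, {\em The embedding of homeomorphisms of the plane in continuous flows}, Pacific J. Math. {\bf 41} (1972), 421--436.

\bibitem[Ke]{Ke} A. S. Kechris, {\em Classical Descriptive Set Theory}, Springer, 1995.

\bibitem[K]{K} B. von Ker\'ekj\'art\'o, {\em \"Uber die fixpunktfreien Abbildungen der Ebene}, Acta Sci. Math. (Szeged) {\bf 6} (1934), 226--234.

\bibitem[L]{L} F. Le Roux, {\em Classes de conjugaison des flots du plan topologiquement \'equivalents au flot de Reeb}, C. R. Acad. Sci. Paris S\'er. I {\bf 328} (1999), 45--50.

\bibitem[LORS]{LORS} F. Le Roux, A. G. O'Farrell, M. Roginskaya and I. Short, {\em Flowability of plane homeomorphisms}, Ann. Inst. Fourier {\bf 62} (2012), 619--639.

\bibitem[Mal]{Mal} D. Malicet, {\em Random walks on ${\rm Homeo}(S^1)$}, Comm. Math. Phys. {\bf 356} (2017), 1083--1116.

\bibitem[M]{M} S. Matsumoto, {\em Flows of flowable Reeb homeomorphisms}, Ann. Inst. Fourier {\bf 62} (2012), 887--897; arXiv:1104.3637.

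\bibitem[Mi]{Mi} E. Michael, {\em Continuous selections II}, Ann. of Math. {\bf 64} (1956), 562--580.

\bibitem[N]{N} S. B. Nadler, Jr., {\em Continuum Theory: An Introduction}, Marcel Dekker, 1992.

\bibitem[U]{U} W. R. Utz, {\em The embedding of homeomorphisms in continuous flows}, Topology Proc. {\bf 6} (1981), 159--177.

\end{thebibliography}

\end{document}
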